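\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{lmodern}
\usepackage[margin=1.2in]{geometry}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\term}{\textbf}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dom}{dom}
\def\Cantor{2^\omega}
\def\D{\mathcal{D}}
\def\I{\mathcal{I}}
\def\ZF{\mathsf{ZF}}
\def\ZFC{\mathsf{ZFC}}
\def\DC{\mathsf{DC}}
\def\CH{\mathsf{CH}}
\def\PSP{\mathsf{PSP}}

\begin{document}

\title[Self-Embeddings of the Turing Degrees]{Self-Embeddings of the Turing Degrees: It is Consistent that the Identity is the Only One}
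\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under $\CH$, the partial order of Turing degrees contains many copies of itself. We prove that it is consistent with $\ZFC$ that the identity is the only embedding of the Turing degrees into themselves. The main step is a theorem of $\ZF + \DC$: an embedding whose values on some cone are hyperarithmetic in their arguments is the identity everywhere. The embedding is not assumed to be measurable, to be surjective or to preserve joins. These results imply both the rigidity of the Turing degrees and the independence of Sacks's embedding conjecture, each of which was proved only recently. We also show that the identity is the only Borel self-embedding and that, in $\ZF + \DC$ with the perfect set property, it is the only self-embedding of any kind.
\end{abstract}

\maketitle

\section{Introduction}

Two old problems about the partial order $\D$ of Turing degrees pull in opposite directions. The first is Sacks's conjecture that $\D$ contains a copy of every partial order of size continuum in which each element has countably many predecessors~\cite{sacks1963}. The second is the rigidity problem, which asks whether $\D$ has an automorphism other than the identity.

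Both have now been solved. Sacks proved his conjecture from $\CH$. Higuchi and Lutz~\cite{higuchilutz} showed that it fails, already for orders of height three, in the Borel setting and in $\ZF$ with the perfect set property. Srinivasan~\cite{srinivasan} then showed that failure at height three is consistent with $\ZFC$. Rigidity was proved in a recent preprint of OpenAI~\cite{openai}.

There is a question which lies behind both problems: how does $\D$ embed into \emph{itself}? Rigidity rules out only surjective embeddings. If Sacks's conjecture holds then there are others, since we may embed $\D$ together with one extra point and then forget that point. So the most that one could hope for is that it is \emph{consistent} that there are no self-embeddings besides the identity. We will show that it is.

\begin{theorem}\label{thm:independent}
If $\ZFC$ is consistent, then the statement ``the identity is the only embedding of the Turing degrees into themselves'' is independent of $\ZFC$.
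\end{theorem}

Embeddings are harder to control than automorphisms. An automorphism preserves every definable relation, and Slaman and Woodin used this to show that it is induced by an arithmetic function on the reals (see~\cite{slaman}). An embedding need not preserve even joins, and it may be built by an arbitrary transfinite recursion. Most of our work goes into extracting some regularity from such a map.

We now state our results precisely, in $\ZFC$ and in the two other settings considered by Higuchi and Lutz, and explain which earlier ideas go into the proofs.

\subsection{Embeddings of cones}

It costs nothing to prove our theorems for cones. For a real $e$, let $\D_e$ be the set of degrees which compute $e$. An \term{embedding} of $\D_e$ is a function $f\colon \D_e \to \D$ such that
\[
    x \leq_T y \iff f(x) \leq_T f(y).
\]
Here $f(x)$ denotes the image of the degree of the real $x$. It is a set of reals, and in expressions which depend only on Turing degree we let it stand for any of its members.

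\begin{definition}
An embedding $f$ of $\D_e$ is \term{trivial} if $f(x)\oplus e \equiv_T x$ for all $x \geq_T e$.
\end{definition}

A trivial embedding of $\D$, or of any cone into itself, is the identity. In general the join with $e$ is needed, because we can send the least element of $\D_e$ to the computable degree and leave everything else alone. The following theorem, together with Sacks's result under $\CH$, gives Theorem~\ref{thm:independent}.

\begin{restatable}{theorem}{mainzfc}\label{thm:zfc}
Suppose $V$ satisfies $\ZFC + \CH$ and $G$ is generic over $V$ for the countable support product of $\omega_2$ copies of Sacks forcing. Then in $V[G]$, every embedding of a cone into the Turing degrees is trivial.
\end{restatable}

In this model, then, $\D$ is not isomorphic to any proper suborder of itself, and $\D_a$ embeds into $\D_b$ only when $b \leq_T a$.

\subsection{An obstacle to nontrivial embeddings}

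Write $\leq_h$ for hyperarithmetic reducibility and call an embedding $f$ \term{bounded} if $f(x) \leq_h x$ for all $x$ in some cone. All of our results go through the next theorem.

\begin{restatable}[$\ZF + \DC$]{theorem}{mainbounded}\label{thm:bounded}
Every bounded embedding of a cone into the Turing degrees is trivial.
\end{restatable}

Nerode and Shore~\cite{nerodeshore} proved that every automorphism of $\D$ is the identity on a cone, so Theorem~\ref{thm:bounded} contains the rigidity theorem. Its proof uses neither that theorem nor the Slaman--Woodin analysis.

What it does use is a decoding method which Steifer~\cite{steifer} introduced to show that Turing equivalence is not a universal countable Borel equivalence relation. Kjos-Hanssen has used the same method to prove a version of Martin's conjecture for Lebesgue measure; see Liu~\cite{liu}, who also points out its kinship with the argument of~\cite{openai}. Those results concern Borel functions. The new part of Theorem~\ref{thm:bounded} is a way of applying the method to a function which may not be measurable.

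\subsection{The \texorpdfstring{$\ZF$}{ZF} setting}

Let $\PSP$ be the statement that every uncountable set of reals has a perfect subset. It follows from the Axiom of Determinacy.

\begin{restatable}[$\ZF + \DC + \PSP$]{theorem}{mainpsp}\label{thm:psp}
Every embedding of a cone into the Turing degrees is trivial.
\end{restatable}

\subsection{The Borel setting}

Call an embedding \term{Borel} if it is induced by a Borel function on the reals.

\begin{restatable}{theorem}{mainborel}\label{thm:borel}
Every Borel embedding of a cone into the Turing degrees is trivial.
\end{restatable}

The closest earlier work is that of Lutz and Siskind~\cite{lutzsiskind}, who proved part 1 of Martin's conjecture for order-preserving functions and deduced that Turing reducibility with an isolated point added is not Borel reducible to Turing reducibility. Their methods control an embedding on a cone. Theorem~\ref{thm:bounded} lets us pass from a cone to every degree.

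\section{Bounded embeddings are trivial}

In this section we work in $\ZF + \DC$ and prove Theorem~\ref{thm:bounded}. Fix an embedding $f$ of $\D_e$.

The plan is to show that for every $a \geq_T e$ there is a real $u \geq_T a$, obtained by adding random information to $a$, such that $f(u)$ computes $a$. Random information does not help to compute any particular real, so this conflicts with $f$ being an embedding unless $f$ is trivial. We find $u$ in two stages. First we show how to recover $a$ from a Borel function which reproduces its own values. Then we find such a function inside $f$.

\subsection{Preliminaries}

We need three classical facts. For the first two, see~\cite{sacks1963} and~\cite[Chapter IV]{sacks1990}.

\begin{fact}\label{fact:cones}
If $w \nleq_T a$ then $\{z \mid w \leq_T a\oplus z\}$ is both null and meager. If $w \nleq_h a$ then $\{z \mid w \leq_h a\oplus z\}$ is meager.
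\end{fact}

\begin{fact}\label{fact:hyp}
For every real $c$ there are Borel functions $H_0, H_1, \ldots$ such that for almost every $z$, each real hyperarithmetic in $c\oplus z$ is equal to some $H_k(z)$.
\end{fact}

Indeed, $\omega_1^{c\oplus z} = \omega_1^c$ for almost every $z$, so we may use the reals computed from $(c\oplus z)^{(\alpha)}$ for $\alpha < \omega_1^c$.

\begin{fact}[Posner--Robinson~\cite{posnerrobinson}]\label{fact:pr}
If $b \nleq_T x$ then for every real $y$ there is some $a \geq_T x$ such that $y \leq_T a\oplus b$ and $b \nleq_T a$.
\end{fact}

The usual statement, relativized to $x$, gives $a' \equiv_T a\oplus b \equiv_T y\oplus b\oplus x'$, and this implies $b \nleq_T a$.

Our first lemma says that an embedding cannot lose much information. Call a sequence of reals $\bar a = \langle a_n\rangle_{n \in \omega}$ \term{independent} if $a_n \nleq_T e\oplus\bigoplus_{k \neq n}a_k$ for each $n$. By Fact~\ref{fact:cones} and Fubini's theorem, almost every sequence is independent.

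\begin{lemma}\label{lemma:markers}
Suppose $\bar a$ is independent and $m_n \in f(e\oplus a_n)$ for each $n$. There is a conull and comeager set $\Gamma \subseteq \Cantor$ such that for each $S \in \Gamma$ there is some $y \leq_T f(e\oplus \bar a\oplus S)$ with
\[
    S = \{n \mid m_n \leq_T y\}.
\]
In particular, each $S \in \Gamma$ is arithmetic in $\bar m\oplus f(e\oplus\bar a\oplus S)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ consist of those $S$ such that $a_n \nleq_T e\oplus S\oplus\bigoplus_{k \neq n}a_k$ for all $n$. It is conull and comeager by Fact~\ref{fact:cones}. For $S \in \Gamma$, let $x$ be the join of $e$ with the sequence obtained from $\bar a$ by replacing $a_n$ with zeros for each $n \notin S$. Then $e\oplus a_n \leq_T x$ if and only if $n \in S$, so any $y \in f(x)$ works.
\end{proof}

\subsection{Decoding a real from a Borel function}

Let $\Omega$ be the set of functions $z\colon \omega^{<\omega} \to 2$, with the coin-flipping measure $\lambda$. We identify $\Omega$ computably with $\Cantor$. For $z \in \Omega$, $n \in \omega$ and $a \in \Cantor$, define elements $z^{[n]}$ and $z * a$ of $\Omega$ by
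\[
    z^{[n]}(\nu) = z(n^\frown\nu), \qquad (z * a)(\nu) = z(\nu) + a(|\nu|) \bmod 2.
\]
We call the $z^{[n]}$ the \term{children} of $z$. If $z$ has distribution $\lambda$ then so do $z * a$ and each child of $z$, and the children are independent. Also $(z * a)^{[n]} = z^{[n]} * a^-$, where $a^-$ is $a$ with its first bit removed.

The proof of the next lemma is Steifer's argument~\cite[Section 3]{steifer}. It is shorter here because our children are independent.

\begin{lemma}\label{lemma:decode}
Suppose $F\colon \Omega \to \Cantor$ is Borel, is injective on a conull Borel set and satisfies
\[
    \lim_{n \to \infty}\lambda\{z \mid F(z^{[n]}) \leq_T F(z)\} = 1.
\]
Then for every real $a$ and almost every $z$, we have $a \leq_T F(z)\oplus F(z * a)$.
\end{lemma}

\begin{proof}
Fix $0 < \delta < 1/27$. Choose distinct $n_1, n_2, n_3$ so that, off a set of measure less than $\delta/2$, $F(z)$ computes all three reals $F(z^{[n_j]})$. Consider the tuple consisting of the bit $z(\varnothing)$ and the least indices of these three reductions (or $0$, where there is none). Since $F$ is almost everywhere injective, this tuple is almost everywhere a Borel function of $F(z)$. Borel sets can be approximated by clopen sets with respect to the distribution of $F(z)$. So, off another set of measure less than $\delta/2$, the tuple can be looked up in a finite table from finitely many bits of $F(z)$. Thus there are a Borel set $U$ with $\lambda(U) < \delta$ and Turing functionals $\Psi_0, \ldots, \Psi_3$ such that for $z \notin U$,
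\[
    \Psi_0^{F(z)}(0) = z(\varnothing) \quad\text{and}\quad \Psi_j^{F(z)} = F(z^{[n_j]}) \text{ for } j = 1, 2, 3.
\]

Now consider the following recursive procedure, which has two oracles $u$ and $v$. On input $0$, it returns $\Psi_0^u(0) + \Psi_0^v(0) \bmod 2$. On input $k + 1$, it runs three copies of itself in parallel on input $k$, with oracles $\Psi_j^u$ and $\Psi_j^v$ for $j = 1, 2, 3$, and returns the first value which is returned by two of them.

Let $E(a, N)$ be the set of $z$ for which the procedure with oracles $F(z)$ and $F(z * a)$ fails to return $a(k)$ for some $k < N$. We claim that $\lambda(E(a, N)) \leq 3\delta$ for all $a$ and $N$. This is clear for $N = 0$. Suppose that $z$ and $z * a$ are outside $U$ and that at most one of the $z^{[n_j]}$ is in $E(a^-, N)$. Then the procedure is correct on input $0$, and on each of the inputs $1, \ldots, N$ two of its three copies return the correct value. Hence $z \notin E(a, N + 1)$. By induction and independence,
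\[
    \lambda(E(a, N + 1)) \leq 2\delta + 3(3\delta)^2 \leq 3\delta.
\]
The sets $E(a, N)$ increase with $N$, so $F(z)\oplus F(z * a)$ computes $a$ with probability at least $1 - 3\delta$. Since $\delta$ can be arbitrarily small, we are done.
\end{proof}

\subsection{Finding a Borel function inside an embedding}

If $f$ is bounded then, on random inputs, it is a union of countably many pieces of Borel functions. The difficulty is that the pieces may be non-measurable, so that $z$, its children and their translates never lie in the pieces we want. We get around this by asking different children to lie in different pieces and choosing at random which child gets which request. The set of children at which a given request fails will be Borel in $z$. Such a set cannot avoid a random set unless it is finite.

Call a set \term{thick} if it meets every Borel set of positive measure. Every set $R$ has a \term{hull}: a Borel set $B \supseteq R$ such that $R$ meets every Borel subset of $B$ of positive measure. In this case $R \cup (\Omega\setminus B)$ is thick.

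\begin{lemma}\label{lemma:thick}
If $A_0, A_1, \ldots$ are thick subsets of $\Omega$ then so is $\{z \mid \forall n\ z^{[n]} \in A_n\}$.
\end{lemma}

\begin{proof}
It is enough to meet each compact set $K$ of positive measure. Identify $z$ with $(z(\varnothing), z^{[0]}, z^{[1]}, \ldots)$. By Fubini's theorem we can choose these coordinates one at a time, with $z^{[n]} \in A_n$, so that the section of $K$ over the coordinates chosen so far always has positive measure. Since $K$ is closed, the resulting point is in $K$.
\end{proof}

\begin{lemma}\label{lemma:lower}
Suppose $f$ is bounded, $a \geq_T e$ and $w \nleq_T a$. Then there is some $u \geq_T a$ such that $a \leq_T f(u)$ and $w \nleq_T u$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:cones}, there is an independent sequence $\bar a$ with $w \nleq_T a\oplus\bar a$. Choose $\bar m$ as in Lemma~\ref{lemma:markers}. For $z \in \Omega$, let
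\[
    g(z) = f(a\oplus\bar a\oplus z), \qquad \tau_0(z) = z, \qquad \tau_1(z) = z * a.
\]
Since $f$ preserves order, $g(\tau_i(z^{[n]})) \leq_T g(z)$ for all $z$, $n$ and $i$.

\step{Step 1: Split \boldmath$g$ into pieces.} Since $f$ is bounded and preserves order, there is a real $c$ such that $g(z) \leq_h c\oplus z$ for all $z$. Take $H_k$ as in Fact~\ref{fact:hyp} and consider the Borel set
\[
    \{(z, y) \mid y = H_k(z) \text{ for some $k$, and $z$ is arithmetic in } \bar m\oplus y\}.
\]
By Lemma~\ref{lemma:markers}, for almost every $z$ this set contains $(z, y)$ for all $y \in g(z)$. Its sections in both directions are countable. By two applications of the Lusin--Novikov theorem~\cite[Theorem 18.10]{kechris}, it is the union of the graphs of Borel injections $\phi_0, \phi_1, \ldots$ with Borel domains. Let
\[
    R_k = \{z \in \dom(\phi_k) \mid \phi_k(z) \in g(z)\}
\]
and let $B_k \subseteq \dom(\phi_k)$ be a hull of $R_k$. Then $\bigcup_k R_k$ is conull. For $k \in \omega$ and $i < 2$, the set
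\[
    A_{k, i} = \{z \mid \tau_i(z) \in R_k \text{ or } \tau_i(z) \notin B_k\}
\]
is thick.

\step{Step 2: Assign requests to children at random.} For $z \in B_l$, let
\[
    T_{k, i, l}(z) = \{n \mid \tau_i(z^{[n]}) \in B_k \text{ and } \phi_k(\tau_i(z^{[n]})) \nleq_T \phi_l(z)\},
\]
and let this set be empty for other $z$. It is a Borel function of $z$. Suppose we choose $\sigma\colon \omega \to \omega\times 2$ at random, with independent values drawn from a fixed distribution of full support. For each $z$, it is almost surely the case that
\begin{equation}\label{eq:hit}
    \text{for all $k, i, l$, if $T_{k, i, l}(z)$ is infinite then it contains some $n$ with $\sigma(n) = (k, i)$.}
\end{equation}
By Fubini's theorem, we can fix a single $\sigma$ for which~\eqref{eq:hit} holds for almost every $z$. Let $W$ be the set of $z$ which satisfy~\eqref{eq:hit} and have $z^{[n]} \in A_{\sigma(n)}$ for all $n$. By Lemma~\ref{lemma:thick}, $W$ is thick.

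Define Borel sets
\[
    C_l = \{z \in B_l \mid T_{k, i, l}(z) \text{ is finite for all $k$ and $i$}\}.
\]
We claim that $W \cap R_l \subseteq C_l$. Let $z \in W \cap R_l$ and suppose that $\sigma(n) = (k, i)$ and $\tau_i(z^{[n]}) \in B_k$. Since $z^{[n]} \in A_{k, i}$, we have $\tau_i(z^{[n]}) \in R_k$ and therefore
\[
    \phi_k(\tau_i(z^{[n]})) \equiv_T g(\tau_i(z^{[n]})) \leq_T g(z) \equiv_T \phi_l(z).
\]
So $T_{k, i, l}(z)$ contains no $n$ with $\sigma(n) = (k, i)$, and by~\eqref{eq:hit} it is finite. This proves the claim. Since $W$ is thick and $\bigcup_l R_l$ is conull, it follows that the Borel set $\bigcup_l C_l$ is conull.

\step{Step 3: Define the Borel function.} For $z \in \bigcup_l C_l$, let $l(z)$ be the least $l$ with $z \in C_l$ and put
\[
    F(z) = 0^{l(z)}1^\frown\phi_{l(z)}(z).
\]
Let $F$ be constant elsewhere. Then $F$ is Borel and is injective on $\bigcup_l C_l$. We claim that for each $i < 2$,
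\begin{equation}\label{eq:reproduce}
    \lim_{n \to \infty}\lambda\{z \mid F(\tau_i(z^{[n]})) \leq_T F(z)\} = 1.
\end{equation}
Given $\varepsilon > 0$, choose $K$ so that $l(z) < K$ with probability greater than $1 - \varepsilon$. The same is then true of $l(\tau_i(z^{[n]}))$, for every $n$. The set $\bigcup_{k < K}T_{k, i, l(z)}(z)$ is finite for almost every $z$, so each sufficiently large $n$ is outside it with probability greater than $1 - \varepsilon$. When both events occur, $F(z)$ computes $F(\tau_i(z^{[n]}))$. This proves~\eqref{eq:reproduce}.

\step{Step 4: Decode \boldmath$a$.} By~\eqref{eq:reproduce} with $i = 0$, Lemma~\ref{lemma:decode} applies to $F$. So for almost every $z$ and all $n$, $a$ is computable from $F(z^{[n]})\oplus F(z^{[n]} * a)$. By~\eqref{eq:reproduce} for both values of $i$, it follows that $a \leq_T F(z)$ for almost every $z$.

Finally, fix $l$ such that $l(z) = l$ on a set of positive measure. By Fact~\ref{fact:cones},
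\[
    \{z \mid l(z) = l,\ a \leq_T F(z) \text{ and } w \nleq_T a\oplus\bar a\oplus z\}
\]
is a Borel subset of $B_l$ of positive measure. It therefore contains some $z \in R_l$. For this $z$ we have $F(z) \in g(z)$, so $u = a\oplus\bar a\oplus z$ is as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bounded}}

Two applications of Lemma~\ref{lemma:lower} now finish the argument.

\mainbounded*

\begin{proof}
Let $f$ be a bounded embedding of $\D_e$, let $x \geq_T e$ and let $b \in f(x)$.

First suppose that $x \nleq_T b\oplus e$. Lemma~\ref{lemma:lower} gives some $u \geq_T b\oplus e$ with $b \leq_T f(u)$ and $x \nleq_T u$. But then $f(x) \leq_T f(u)$, which is impossible since $f$ is an embedding.

Next suppose that $b \nleq_T x$. By Fact~\ref{fact:pr}, there is some $a \geq_T x$ such that $f(x\oplus b) \leq_T a\oplus b$ and $b \nleq_T a$. Lemma~\ref{lemma:lower} gives some $u \geq_T a$ with $a \leq_T f(u)$ and $b \nleq_T u$. Since $x \leq_T u$, we also have $b \leq_T f(u)$. Hence $f(x\oplus b) \leq_T f(u)$ and so $b \leq_T u$, which is again a contradiction. Thus $b\oplus e \equiv_T x$.
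\end{proof}

\section{Unbounded embeddings need not exist}

To prove the remaining theorems we must show that, in each of our three settings, all embeddings are bounded. In each case we first show that the range of the embedding is \term{cofinal}, meaning that every real is computable from one of its elements. We then use a continuous piece of the embedding to show that $f(x)$ cannot know much more than $x$. We begin with the two easy cases, which serve as a model for the third.

\subsection{\texorpdfstring{$\ZF + \DC + \PSP$}{ZF + DC + PSP} and Borel cases}

Cofinality comes from the theorem on perfect sets which also underlies the negative results of~\cite{higuchilutz}.

\begin{theorem}[Lutz--Siskind~\cite{lutzsiskind}]\label{thm:ls}
Let $A \subseteq \Cantor$ be perfect and let $b$ compute each member of some countable dense subset of $A$. Then every real is computable from $b$ together with four members of $A$.
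\end{theorem}

\begin{lemma}[$\ZF + \DC$]\label{lemma:perfect}
If $f$ is an embedding of $\D_e$ and the set $\{(x, y) \mid x \geq_T e \text{ and } y \in f(x)\}$ has a perfect subset, then $f$ is trivial.
\end{lemma}

\begin{proof}
Both coordinate projections are countable-to-one on this set, so both are injective on some perfect subset of it. Hence there are continuous injections $h_0, h_1\colon \Cantor \to \Cantor$ with $h_1(t) \in f(h_0(t))$ for all $t$. If $t_0, t_1, \ldots$ are dense in $\Cantor$ then $f(\bigoplus_n h_0(t_n))$ computes each $h_1(t_n)$. The range of $f$ is directed, so Theorem~\ref{thm:ls}, applied to the range of $h_1$, shows that the range of $f$ is cofinal.

We can therefore choose $c \geq_T e$ such that both $c$ and $f(c)$ compute codes for $h_0$ and $h_1$. Let $x \geq_T c$ and $y \in f(x)$. Then
\[
    f(h_0(y)) \equiv_T h_1(y) \leq_T y \equiv_T f(x),
\]
so $h_0(y) \leq_T x$. By compactness, the inverse of $h_0$ is computable from $c$, so $y \leq_T x$. Thus $f$ is bounded and Theorem~\ref{thm:bounded} applies.
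\end{proof}

The set in Lemma~\ref{lemma:perfect} is uncountable. It has a perfect subset if $\PSP$ holds. It also has one if $f$ is Borel, since it is then a Borel set. This proves Theorems~\ref{thm:psp} and~\ref{thm:borel}.

\subsection{\texorpdfstring{$\ZFC$}{ZFC} case: the model}

With the Axiom of Choice, we have no reason to expect the graph of an embedding to contain a perfect set. In the model of Theorem~\ref{thm:zfc} we will get a weaker substitute. The use of Sacks forcing for independence results about $\D$ goes back to Groszek and Slaman~\cite{groszekslaman1983}, and Srinivasan~\cite{srinivasan} also works with a Sacks product.

A \term{cube} is a product $\prod_{j \in J}P_j$ of countably many perfect subsets of $\Cantor$. We build subcubes as follows. A \term{grid} on a cube assigns to each coordinate $j$ a finite, nonempty family of disjoint, nonempty clopen subsets of $P_j$, called \term{cells}, in such a way that for all but finitely many $j$ the only cell is $P_j$. A \term{box} is a product of cells, one from each coordinate, and a \term{point of the grid} is a point in one of its finitely many boxes. We may \term{shrink} a cell by replacing it with a nonempty clopen subset, or \term{split} it by replacing it with two disjoint such subsets. Suppose we carry out a sequence of these operations in which each coordinate has all of its cells split infinitely often. What remains of each coordinate is an uncountable compact set, so the points which belong to every grid include a cube. For example, by shrinking the boxes one at a time into dense open sets, we see that every dense $G_\delta$ subset of a cube contains a cube.

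From now on, $V$ and $G$ are as in Theorem~\ref{thm:zfc}. A forcing condition $p$ is given by a cube $[p]$ whose index set $\dom(p)$ is a countable subset of $\omega_2$. We write $s = \langle s_\alpha \mid \alpha < \omega_2\rangle$ for the generic sequence of reals, and we call a cube coded in $V$ a \term{ground cube}. We use the following standard properties of this forcing. See~\cite{baumgartner, geschkequickert} for the first three. The fourth is a consequence of the third; see~\cite[Sections 2.3 and 6.3]{bartoszynskijudah}.

\begin{fact}\label{fact:sacks}\leavevmode
\begin{enumerate}
    \item $\omega_1$ is preserved.
    \item If $p$ forces $\dot x \in \omega^\omega$ then there are $q \leq p$ and a continuous function $F\colon [q] \to \omega^\omega$ in $V$ such that $q$ forces $\dot x = F(\dot s\rest\dom(q))$. We say that $q$ \term{reads} $\dot x$ by $F$.
    \item For every $g \in \omega^\omega$ in $V[G]$ there is a sequence $\langle L_k\rangle_{k \in \omega}$ in $V$ with $|L_k| \leq 2^k$ and $g(k) \in L_k$ for all $k$. In particular, $g$ is bounded pointwise by a function in $V$.
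    \item In $V[G]$, each comeager subset of a perfect Polish space coded in $V$ contains a dense $G_\delta$ set coded in $V$.
\end{enumerate}
\end{fact}

By (4), each comeager subset of a ground cube contains a ground cube. Here is our substitute for a perfect subset of the graph. Its proof is a routine $\Delta$-system argument.

\begin{lemma}\label{lemma:piece}
In $V[G]$, let $f$ be an embedding of $\D_e$. There are a continuous function $h\colon (\Cantor)^\omega \to \Cantor$ and a continuous injection $\pi\colon \Cantor \to \Cantor$ such that the set
\[
    R = \{t \in (\Cantor)^\omega \mid h(t) \in f(e\oplus\pi(t_0))\}
\]
meets every comeager subset of every ground cube in $(\Cantor)^\omega$. Moreover, $h$ is not constant on any such cube.
\end{lemma}

\begin{proof}
Work in $V$, below any condition $p$ which forces that $\dot f$ is an embedding of $\D_{\dot e}$. For each limit ordinal $\alpha < \omega_2$, let $\dot x_\alpha$ name an element of $\dot f(\dot e\oplus\dot s_\alpha)$. Choose $p_\alpha \leq p$ which reads $\dot x_\alpha$ by some $F_\alpha$ and whose domain contains $[\alpha, \alpha + \omega)$.

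By $\CH$ and the $\Delta$-system lemma, there is a set $I$ of size $\aleph_2$ such that for $\alpha \in I$ we have $\dom(p_\alpha) = A_0 \cup D_\alpha$, where $A_0$ and the sets $D_\alpha$ are pairwise disjoint and $[\alpha, \alpha + \omega) \subseteq D_\alpha$. Identify each $D_\alpha$ with $\omega$ so that $\alpha$ corresponds to $0$. By $\CH$ again, we may assume that all of the $[p_\alpha]$ become the same cube $[q]\times C$, where $\dom(q) = A_0$ and $C \subseteq (\Cantor)^\omega$, and that all of the $F_\alpha$ become the same function $F$. Note that $q \leq p$.

Let $r \leq q$ and let $C' \subseteq C$ be a cube. Choose $\alpha \in I$ with $D_\alpha$ disjoint from $\dom(r)$, and extend $r$ by placing $C'$ on $D_\alpha$. The resulting condition also extends $p_\alpha$. By density, $q$ forces that every ground cube in $C$ contains a point $t$ with
\[
    F(s\rest A_0, t) \in f(e\oplus t_0).
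\]
Now take a coordinatewise homeomorphism from $(\Cantor)^\omega$ to $C$ which lies in $V$. Let $h$ be its composition with $F(s\rest A_0, \cdot)$ and let $\pi$ be its action on coordinate $0$. Then $R$ meets every ground cube, and hence every comeager subset of one.

If $h$ were constant on a ground cube then, since $f$ is injective, the points of $R$ in that cube would have only countably many values of $t_0$. The points which avoid those values are comeager in the cube, so this is impossible.
\end{proof}

\subsection{A coding lemma}

Next we need a replacement for Theorem~\ref{thm:ls}. In the proof of that theorem, which builds on the coding of Groszek and Slaman~\cite{groszekslaman1998}, two pairs of reals take turns telling a decoder how to read the next message from the other pair. We follow the same pattern, but our coding has to succeed at every point of a cube. In the statement, think of $b(\rho, t)$ as an upper bound for infinitely many reals $x_n(\rho, t)$, each of which has its own block of coordinates.

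\begin{lemma}\label{lemma:coding}
Let $C_A$ and $C_B$ be cubes with index sets $A$ and $B$, and let $B_0, B_1, \ldots$ be disjoint subsets of $B$. Let $b, x_0, x_1, \ldots\colon C_A\times C_B \to \Cantor$ be continuous, and suppose that the following hold for each $n$.
\begin{enumerate}
    \item $x_n(\rho, t)$ depends only on $\rho$ and $t\rest B_n$.
    \item There is a finite set of Turing functionals such that for every $(\rho, t)$, one of them computes $x_n(\rho, t)$ from $b(\rho, t)$.
    \item The set of $(\rho, t, t')$ with $x_n(\rho, t) \neq x_n(\rho, t')$ is dense in $C_A\times C_B^2$.
\end{enumerate}
Then for every real $y$ there are cubes $C^* \subseteq C_A$ and $C^0, \ldots, C^7 \subseteq C_B$ and a Turing functional which computes $y$ from $\bigoplus_{j < 8}b(\rho, t^j)$ whenever $\rho \in C^*$ and $t^j \in C^j$ for each $j$.
\end{lemma}

\begin{proof}
We build a sequence of grids on $C_A\times C_B^8$. It helps to imagine four players, numbered $0$ to $3$. Player $P$ owns $t^{2P}$ and $t^{2P + 1}$, and her oracle is $b(\rho, t^{2P})\oplus b(\rho, t^{2P + 1})$. By (2), there is a number $K_n$ such that at every point, some program with index at most $K_n$ uses this oracle to search for a difference between $x_n(\rho, t^{2P})$ and $x_n(\rho, t^{2P + 1})$. This program halts exactly when the two reals differ, and it takes more than $N$ steps if they agree on their first $N$ bits.

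\step{The decoder.} The decoder holds two numbers $K$ and $\ell$. The \term{signal} of a player is the least $m > \ell$ such that some program with index at most $K$ halts with her oracle in exactly $m$ steps. In round $r$, players $0$ and $1$ are \term{active} if $r$ is even, and players $2$ and $3$ are active if $r$ is odd. The decoder waits for the signals of the two active players. It outputs $0$ if the lower-numbered player has the smaller signal and $1$ otherwise. It then replaces $K$ by the smaller signal and $\ell$ by the larger.

\step{Symmetry.} At each moment, each player has a collection of \term{fresh} blocks $B_n$. Initially all blocks are fresh. We always require that each coordinate in a fresh block of $P$ has a single cell, and that it is the same cell for $t^{2P}$ as for $t^{2P + 1}$. Call a point \term{\boldmath$P$-symmetric} if $t^{2P}$ and $t^{2P + 1}$ agree on the fresh blocks of $P$. Our requirement ensures that every box contains a $P$-symmetric point.

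Let $O$ be an open set which depends only on $\rho$, $t^{2P}$ and $t^{2P + 1}$. We can \term{decide} $O$, meaning that we can shrink the grid so that each box either is contained in $O$ or has no $P$-symmetric point in $O$. To do so, go through the boxes in turn. If the current box has a $P$-symmetric point in $O$, shrink finitely many of its cells around that point so that the box lies in $O$. This can be done without touching the other players' coordinates, and while treating the two copies of each fresh coordinate alike.

Say that $P$ is \term{\boldmath$(K^+, \ell^-)$-ready} if at every $P$-symmetric point of the grid, every program with index at most $K^+$ which halts with her oracle does so within $\ell^-$ steps. Given $K^+$, we can make $P$ ready for some $\ell^-$: decide the halting set of each of these programs and use compactness. Readiness persists as long as the fresh blocks of $P$ do not change.

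\step{The induction hypothesis.} Before round $r$, the fresh blocks of every player will be the $B_n$ with $n \geq r$, and there will be numbers $K^+, \ell^-, \ell^+$ with the following properties.
\begin{itemize}
    \item At every point of the grid, the decoder completes $r$ rounds, outputs $y\rest r$ and then holds numbers with $K_r \leq K \leq K^+$ and $\ell^- \leq \ell \leq \ell^+$.
    \item Both players who are active in round $r$ are $(K^+, \ell^-)$-ready.
\end{itemize}
To begin, make players $0$ and $1$ both $(K_0, \ell_0)$-ready for some $\ell_0$, and start the decoder with $K = K_0$ and $\ell = \ell_0$.

\step{Sending a signal.} Let $P$ be active in round $r$ and let $N \geq \ell^+$. We show how to make her signal exist and exceed $N$ at every point of the grid.

Consider the set of points at which no program with index at most $K^+$ halts with her oracle at a time in $(\ell^-, N]$, and at which $x_r(\rho, t^{2P})$ and $x_r(\rho, t^{2P + 1})$ agree on their first $N$ bits. This set is open. By readiness and (1), it contains every $P$-symmetric point of the grid. So once we decide it, it contains the whole grid.

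Now remove $B_r$ from the fresh blocks of $P$ and decide the set where $x_r(\rho, t^{2P}) \neq x_r(\rho, t^{2P + 1})$. By (1) and (3), every box has a $P$-symmetric point in this set, so it too ends up containing the whole grid.

At each point of the grid, some program with index at most $K_r \leq K$ now halts after more than $N \geq \ell$ steps, so the signal of $P$ exists. No program with index at most $K$ halts at a time in $(\ell, N]$, so the signal exceeds $N$. By compactness, it is also bounded on the grid.

\step{Round \boldmath$r$.} Let $P$ be the active player whose signal must be smaller for the decoder to output $y(r)$, and let $Q$ be the other. Proceed as follows.
\begin{enumerate}
    \item[(a)] Send a signal from $P$ with $N = \max(\ell^+, K_{r + 1})$. Let $\widetilde K$ bound it on the grid.
    \item[(b)] Remove $B_r$ from the fresh blocks of the two inactive players. Then make them both $(\widetilde K, \widetilde\ell)$-ready for some $\widetilde\ell$.
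    \item[(c)] Send a signal from $Q$ with $N = \max(\ell^+, \widetilde K, \widetilde\ell)$.
    \item[(d)] Among the first $r$ coordinates of $C_A\times C_B^8$, in some fixed enumeration, split all cells of those which are not in fresh blocks.
\end{enumerate}
At every point of the grid, the decoder outputs $y(r)$, replaces $K$ by a number in $[K_{r + 1}, \widetilde K]$ and replaces $\ell$ by a number greater than $\widetilde\ell$, which is bounded on the grid. So the induction hypothesis is maintained. No coordinate stays in a fresh block forever, so the points which lie in every grid include a cube. On this cube the decoder computes $y$.
\end{proof}

\subsection{The range of an embedding is cofinal}

For the rest of the section, fix an embedding $f$ of $\D_e$ in $V[G]$. Let $\I$ be the set of reals which are computable from some value of $f$. It is closed under joins and closed downward under Turing reducibility.

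\begin{lemma}\label{lemma:ground}
Every real in $V$ belongs to $\I$.
\end{lemma}

\begin{proof}
Fix a real $y \in V$. We work in $V$ below an arbitrary condition $p$ as in the proof of Lemma~\ref{lemma:piece}, and we keep the notation of that proof.

Choose distinct ordinals $\alpha(\xi, n) \in I$ for $\xi < \omega_2$ and $n < \omega$. For each $\xi$, let $\dot b_\xi$ name an element of $\dot f(\dot e\oplus\bigoplus_n\dot s_{\alpha(\xi, n)})$. It is forced to compute each $\dot x_{\alpha(\xi, n)}$. Extend the condition $\bigcup_n p_{\alpha(\xi, n)}$ to a condition $r_\xi$ which reads $\dot b_\xi$ by some function $b_\xi$, and which also reads a sequence of indices for these reductions together with all of their running times. The points of $[r_\xi]$ at which these indices and running times are correct form a closed set which is forced to contain the generic point. Every nonempty open subset of a cube contains a cube, so this closed set is all of $[r_\xi]$. By compactness, only finitely many indices are used for each $n$.

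Apply the $\Delta$-system lemma and $\CH$ again. We get eight values of $\xi$ for which the domains of the $r_\xi$ pairwise intersect in a set $A \supseteq A_0$, none of the sets $D_{\alpha(\xi, n)}$ meets $A$, and the pairs $([r_\xi], b_\xi)$ are all copies of a single pair $(C_A\times C_B, b)$ under bijections of coordinates which fix $A$. Take one of these $\xi$. Let $B_n \subseteq B$ correspond to $D_{\alpha(\xi, n)}$ and let
\[
    x_n(\rho, t) = F(\rho\rest A_0, t\rest B_n).
\]
We have already verified hypotheses (1) and (2) of Lemma~\ref{lemma:coding}. If (3) failed, there would be a basic open subset of $C_A\times C_B$ on which $x_n(\rho, t)$ does not depend on $t$. Projecting to $A_0$ and $B_n$ would give a condition $q' \leq q$ and a cube $C' \subseteq C$ such that $q'$ forces $F(s\rest A_0, \cdot)$ to be constant on $C'$. We saw in the proof of Lemma~\ref{lemma:piece} that this is impossible.

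So Lemma~\ref{lemma:coding} applies. Place $C^*$ on $A$ and place $C^0, \ldots, C^7$ on the eight sets $\dom(r_\xi)\setminus A$. This gives a condition which extends all eight $r_\xi$. By compactness, the conclusion of Lemma~\ref{lemma:coding} is absolute, so this condition forces that $y$ is computable from the join of the eight reals $\dot b_\xi$. By density, $y \in \I$.
\end{proof}

From here on we work in $V[G]$. We will twice use the following observation. If $y$ is arithmetic in $v$, then there is some $g \in \omega^\omega$ such that $y \leq_T v\oplus d$ for every $d$ which is pointwise above $g$. Indeed, it suffices for $g$ to bound the halting times which define finitely many jumps of $v$.

Fix an independent sequence $\bar a$, together with $\bar m$ and $\Gamma$ as in Lemma~\ref{lemma:markers}.

\begin{lemma}\label{lemma:cofinal}
Every real belongs to $\I$.
\end{lemma}

\begin{proof}
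By Lemma~\ref{lemma:ground}, Fact~\ref{fact:sacks}(3) and the observation above, $\I$ is closed under arithmetic reducibility. We would like to apply Lemma~\ref{lemma:markers}, but we do not yet know that $\bar m \in \I$. The solution is to code instructions for finding the later $m_n$ using the earlier ones.

Let $b \in f(e\oplus\bar a)$ and choose indices $i_n$ with $m_n = \Phi_{i_n}^b$. Divide $\omega$ into consecutive intervals $J_k$ of length $k + 2$. By Fact~\ref{fact:sacks}(3), there is a sequence $\langle L_k\rangle$ in $V$, where $L_k$ is a list of at most $2^k$ tuples, such that $\langle i_n \mid n \in J_k\rangle$ occurs in $L_k$. Let $j_k < 2^k$ be its position in the list.

Given any real $v$, define $S \in \Cantor$ by letting $S\rest J_k$ consist of the $k + 1$ binary digits of $j_{k + 1}$, followed by $v(k)$. Since $\Gamma$ is conull, $S$ is the symmetric difference of two sets $S_1, S_2 \in \Gamma$. Let $y_1, y_2 \in \I$ be the reals which Lemma~\ref{lemma:markers} provides for them. The set
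\[
    E = \{i \mid \Phi_i^b \text{ is total and is computable from exactly one of } y_1, y_2\}
\]
is arithmetic in $b\oplus y_1\oplus y_2$, so it is in $\I$. Also, $n \in S$ if and only if $i_n \in E$. Thus from $E$, $L_k$ and $j_k$ we can compute $S\rest J_k$, and hence $j_{k + 1}$ and $v(k)$. Starting from $j_0 = 0$, this computes $v$ from $E\oplus\langle L_k\rangle$, which is in $\I$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:zfc}}

In Lemma~\ref{lemma:perfect}, we finished by evaluating a continuous piece of $f$ at a point of our choice. Now we can only use generic points, and this is why we settle for a hyperarithmetic bound. The next lemma is a version of the theorem of Solovay~\cite{solovay} that only hyperarithmetic reals can be computed from all sufficiently fast-growing functions. The proof is the usual one, with some extra care to find the function in $V$.

\begin{lemma}\label{lemma:fast}
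If $w \nleq_h u$ and $g \in \omega^\omega$ then there is some $d \in \omega^\omega \cap V$, pointwise above $g$, such that $w \nleq_T u\oplus d$.
\end{lemma}

\begin{proof}
For $\sigma \in \omega^{<\omega}$ and $k \in \omega^\omega$, say that a finite or infinite sequence $\tau$ \term{extends \boldmath$\sigma$ above $k$} if $\tau \supseteq \sigma$ and $\tau(n) \geq k(n)$ for all $n \geq |\sigma|$ in its domain. Consider the pairs $(\sigma, k)$ with $k \in V$, where $(\tau, k') \leq (\sigma, k)$ if $\tau$ extends $\sigma$ above $k$ and $k' \geq k$ pointwise.

Fix a Turing functional $\Phi$. We claim that it is dense for $(\sigma, k)$ to have the property that $\Phi^{u\oplus d} \neq w$ for all $d$ extending $\sigma$ above $k$. Suppose that nothing below $(\sigma, k)$ has this property. Then no $\tau$ extending $\sigma$ above $k$ makes $\Phi^{u\oplus\tau}$ converge and disagree with $w$. On the other hand, by Fact~\ref{fact:sacks}(3), for every $k' \in \omega^\omega$ there is some $d$ extending $\sigma$ above $k'$ with $\Phi^{u\oplus d} = w$. Hence
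\[
    w(n) = i \iff \text{for all $k' \in \omega^\omega$, some $\tau$ extending $\sigma$ above $k'$ has } \Phi^{u\oplus\tau}(n) = i,
\]
where $\tau$ ranges over finite sequences. So the graph of $w$ is $\Pi^1_1(u)$ and thus $w \leq_h u$. This proves the claim.

In $V$, list all the pairs in order type $\omega_1$. Since $\omega_1$ is preserved, some countable initial segment $Q$ of the list contains a pair $(\varnothing, k_0)$ with $k_0 \geq g$ and is such that the sets from the claim, as well as the sets $\{(\sigma, k) \mid |\sigma| \geq n\}$, are all dense in $Q$. The descending sequences in $Q$ which start at $(\varnothing, k_0)$ form a perfect Polish space coded in $V$. Those which meet all of these dense sets are comeager, so by Fact~\ref{fact:sacks}(4), one of them is in $V$. Let $d$ be the union of its first coordinates.
\end{proof}

Fix $h$, $\pi$ and $R$ as in Lemma~\ref{lemma:piece}, and identify $(\Cantor)^\omega$ with $\Cantor$ using a computable pairing function. By Lemma~\ref{lemma:cofinal}, we can fix a real $c$ such that
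\begin{itemize}
    \item $c$ computes $e$, $\bar a$ and a code for $\pi$, and
    \item $f(c)$ computes $\bar m$ and a code for $h$.
\end{itemize}
Both properties pass to every real which computes $c$.

\begin{lemma}\label{lemma:reflect}
If $u \geq_T c$, $w \geq_T e$ and $f(w)$ is arithmetic in $f(u)$, then $w \leq_h u$.
\end{lemma}

\begin{proof}
Suppose $w \nleq_h u$. We will add something to $u$ which makes its image compute a fast-growing function, but which does not help it to compute $w$.

Choose $g$ so that $f(w) \leq_T f(u)\oplus D$ for every function $D$ pointwise above $g$. By Lemma~\ref{lemma:fast} and the uniform continuity of $h$, there is some $d \in V$ with $w \nleq_T u\oplus d$ such that for each $k$, the first $d(k)$ bits of $t$ determine the first $g(k)$ bits of $h(t)$. Choose a $d$-computable sequence of positions $n_0 < n_1 < \ldots$ with $n_k \geq d(k)$ which includes infinitely many positions from each coordinate of $(\Cantor)^\omega$. The points which vanish at all other positions form a ground cube $C$.

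The cube $C$ is $d$-computably homeomorphic to $\Cantor$, so by Fact~\ref{fact:cones}, comeager many $t \in C$ satisfy $w \nleq_T u\oplus t$. Since $h$ is not constant on any ground cube, each of its fibers is nowhere dense in $C$. So we can find $t \in R \cap C$ such that $w \nleq_T u\oplus t$ and $h(t) \neq h(v)$ for every $v$ with only finitely many ones.

Let $D(k)$ be the least $m$ such that $h(t)\rest m \neq h(v)\rest m$ for all $v$ with at most $k$ ones. These $v$ form a compact set, so $D$ is total, and it is computable from $h(t)$ and a code for $h$. If $v$ is obtained from $t$ by erasing all ones at positions $n_k$ and beyond, then $v$ has at most $k$ ones and agrees with $t$ on its first $d(k)$ bits. Hence $D(k) > g(k)$.

Since $t \in R$, the real $h(t)$ is computable from $f(u\oplus t)$. So are $f(u)$ and a code for $h$, and therefore so are $D$ and $f(w)$. Thus $w \leq_T u\oplus t$, contrary to the choice of $t$.
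\end{proof}

\mainzfc*

\begin{proof}
By Theorem~\ref{thm:bounded}, it is enough to show that $f(x) \leq_h x$ for every $x \geq_T c$. Suppose instead that $x \geq_T c$, $y \in f(x)$ and $y \nleq_h x$.

For $t \in (\Cantor)^\omega$, let $t^*$ be the result of adding $y$ to the coordinate $t_0$, bit by bit modulo $2$. The map $t \mapsto t^*$ is a homeomorphism. By Fact~\ref{fact:cones} and Lemma~\ref{lemma:piece}, there is some $t \in R$ such that $t^* \in \Gamma$ and $y \nleq_h x\oplus t^*$. Let $u = x\oplus t^*$.

By Lemma~\ref{lemma:markers}, $t^*$ is arithmetic in $f(u)$. Since $f(u)$ computes $y$ and a code for $h$, both $t$ and $h(t)$ are also arithmetic in $f(u)$. But $h(t) \in f(e\oplus\pi(t_0))$, so Lemma~\ref{lemma:reflect} gives $\pi(t_0) \leq_h u$. As $\pi$ is a continuous injection with a code computable from $u$, we get $t_0 \leq_h u$. Hence $y = t_0 + t^*_0$ is hyperarithmetic in $u$, a contradiction.
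\end{proof}

\section{Borel quasi-orders and the conjectures of Martin and Sacks}

\subsection{Locally countable Borel quasi-orders}

Theorem~\ref{thm:borel} shows that Turing reducibility restricted to the cone above $a$ is Borel reducible to Turing reducibility restricted to the cone above $b$ exactly when $b \leq_T a$. So the cones form an upside-down copy of $\D$ among the locally countable Borel quasi-orders. It also shows that Turing reducibility is not Borel reducible to any restriction of itself which omits even one degree. A universal locally countable Borel quasi-order behaves in the opposite way, since it contains two disjoint copies of itself.

\subsection{Martin's conjecture}

Theorem~\ref{thm:zfc} classifies a natural family of functions on $\D$ with no definability assumption, in a model of the Axiom of Choice, and at every degree rather than on a cone. In these respects it resembles a strong form of Martin's conjecture for embeddings. It does not bear on that conjecture for arbitrary degree-invariant functions, because our proofs use both directions of the equivalence $x \leq_T y \iff f(x) \leq_T f(y)$. The second direction cannot simply be dropped, since the Turing jump is order-preserving, countable-to-one and bounded. We do not know whether injectivity would be enough.

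\subsection{Sacks's conjecture}

Srinivasan~\cite{srinivasan} proved in $\ZFC$ that every locally countable partial order of size at most the dominating number $\mathfrak{d}$ embeds into $\D$. So the conclusion of Theorem~\ref{thm:zfc} requires $\mathfrak{d} < 2^{\aleph_0}$. More generally, it requires Sacks's conjecture to fail. We do not know whether it requires anything else.

\begin{question}
If the Turing degrees have a self-embedding other than the identity, must Sacks's conjecture hold?
\end{question}

\begin{thebibliography}{Sac90}

\bibitem[BJ95]{bartoszynskijudah}
T.~Bartoszy\'nski and H.~Judah, \emph{Set Theory: On the Structure of the Real Line}, A K Peters, 1995.

\bibitem[Bau85]{baumgartner}
J.~E. Baumgartner, Sacks forcing and the total failure of Martin's axiom, \emph{Topology Appl.} 19 (1985), 211--225.

\bibitem[GQ04]{geschkequickert}
S.~Geschke and S.~Quickert, On Sacks forcing and the Sacks property, in \emph{Classical and New Paradigms of Computation and their Complexity Hierarchies}, Kluwer, 2004, 95--139.

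\bibitem[GS83]{groszekslaman1983}
M.~J. Groszek and T.~A. Slaman, Independence results on the global structure of the Turing degrees, \emph{Trans. Amer. Math. Soc.} 277 (1983), 579--588.

\bibitem[GS98]{groszekslaman1998}
M.~J. Groszek and T.~A. Slaman, A basis theorem for perfect sets, \emph{Bull. Symbolic Logic} 4 (1998), 204--209.

\bibitem[HL23]{higuchilutz}
K.~Higuchi and P.~Lutz, A note on a conjecture of Sacks: It is harder to embed height three partial orders than height two partial orders, arXiv:2309.01876, 2023.

\bibitem[Kec95]{kechris}
A.~S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem[Liu26]{liu}
L.~Liu, Lebesgue measure version of Martin conjecture, arXiv:2612.38576, 2026.

\bibitem[LS23]{lutzsiskind}
P.~Lutz and B.~Siskind, Part 1 of Martin's Conjecture for order-preserving and measure-preserving functions, arXiv:2305.19646, 2023.

\bibitem[NS80]{nerodeshore}
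A.~Nerode and R.~A. Shore, Reducibility orderings: theories, definability and automorphisms, \emph{Ann. Math. Logic} 18 (1980), 61--89.

\bibitem[Ope26]{openai}
OpenAI, Rigidity of the Turing degrees, preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[PR81]{posnerrobinson}
D.~B. Posner and R.~W. Robinson, Degrees joining to $\mathbf{0}'$, \emph{J. Symbolic Logic} 46 (1981), 714--722.

\bibitem[Sac63]{sacks1963}
G.~E. Sacks, \emph{Degrees of Unsolvability}, Princeton University Press, 1963.

\bibitem[Sac90]{sacks1990}
G.~E. Sacks, \emph{Higher Recursion Theory}, Springer, 1990.

\bibitem[Sla08]{slaman}
T.~A. Slaman, Global properties of the Turing degrees and the Turing jump, in \emph{Computational Prospects of Infinity, Part I}, World Scientific, 2008, 83--101.

\bibitem[Sol78]{solovay}
R.~M. Solovay, Hyperarithmetically encodable sets, \emph{Trans. Amer. Math. Soc.} 239 (1978), 99--122.

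\bibitem[Sri26]{srinivasan}
K.~Srinivasan, Sacks's embedding conjecture is independent of ZFC, arXiv:2612.23456, 2026.

\bibitem[Ste26]{steifer}
T.~Steifer, On the nonuniversality of Turing equivalence, arXiv:2612.13960, 2026.

\end{thebibliography}

\end{document}
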